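\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\disc}{\mathbb{D}}
\newcommand{\good}{\mathcal{G}}
\newcommand{\SDP}{\mathrm{SDP}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\title[The Lov\'asz theta function of random regular graphs]{The Lov\'asz Theta Function of Random Regular Graphs:\\ the Exact Limit and an $n^{-2/5}$ Correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Banks, Kleinberg and Moore located $\vartheta(\overline{G_{n,d}})$, for a random regular graph of fixed degree $d$, in an interval of length one. We show that with high probability it equals $1+d/(2\sqrt{d-1})+\Theta(n^{-2/5})$, where the correction is positive, unless a short odd cycle already forces a larger value. This exception occurs only for $d\le14$, and $\vartheta$ then equals its value on that cycle exactly. Consequently degree-two sum-of-squares refutes $k$-colorability, for $k\ge3$, precisely when $d\ge4(k-1)^2-1$. We also show that the max-cut semidefinite program falls short of the spectral bound by $\Theta(n^{3/5})$.
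\end{abstract}

\maketitle

\section{Introduction}

As a random graph becomes denser, it stops being colorable long before any known efficient algorithm can prove this. For the random $d$-regular graph $G_{n,d}$, proper $k$-colorings disappear near $d=2k\ln k$~\cite{CEH}. Refuting their existence is conjectured to be hard at least up to the Kesten--Stigum threshold $d_{\mathrm{KS}}=(k-1)^2+1$. Where exactly do the standard refutations start to work? And does a semidefinite program prove anything that a single eigenvalue does not?

The standard semidefinite refutation is the Lov\'asz function $\vartheta(\overline G)$, a lower bound on the chromatic number. It is at least Hoffman's bound $1+d/|\lambda_{\min}|$, which by Friedman's theorem~\cite{Fr} tends to
\[
\kappa_d=1+\frac{d}{2\sqrt{d-1}}\,.
\]
Banks, Kleinberg and Moore~\cite{BKM} proved that with high probability, meaning with probability tending to one as $n\to\infty$,
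\begin{equation}\label{eq:bkm}
\kappa_d-o(1)\le\vartheta(\overline{G_{n,d}})\le\kappa_d+1+o(1)\,.
\end{equation}
The extra $1$ cannot simply be deleted. The graph contains a cycle of any given odd length $g$ with probability bounded away from zero, and such a cycle forces $\vartheta(\overline G)\ge1+\sec(\pi/g)$~\cite{Lo}.

\textbf{Main results.} We close the gap in~\eqref{eq:bkm} for every degree, and find the sign and the order of the next term.

\begin{theorem}\label{thm:col}
For each $d\ge3$ there are constants $0<c<C$ such that the following holds with high probability. Let $g$ be the length of a shortest odd cycle of $G=G_{n,d}$. If $1+\sec(\pi/g)>\kappa_d$, then
\[
\vartheta(\overline G)=1+\sec(\pi/g)\,.
\]
Otherwise,
\[
\kappa_d+c\,n^{-2/5}\le\vartheta(\overline G)\le\kappa_d+C\,n^{-2/5}\,.
\]
\end{theorem}

The first case occurs exactly when $g=3$ and $d\le14$, when $g=5$ and $d\le4$, or when $g\in\{7,9\}$ and $d=3$. The numbers of $\ell$-cycles converge to independent Poisson variables with means $(d-1)^\ell/2\ell$~\cite{Wo}. So the theorem gives the limiting distribution of $\vartheta$ for every $d$, and this is a point mass if and only if $d\ge15$. Hoffman's bound is within $n^{-2/3+o(1)}$ of $\kappa_d$~\cite{HMY}, so $\vartheta$ exceeds it with high probability.

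For the max-cut relaxation there is no exceptional case. Write $A$ for the adjacency matrix, and let
\[
\SDP(G)=\max\{-\ip AX:\ X\succeq0,\ X_{ii}=1\ \text{for all } i\}\,.
\]

\begin{theorem}\label{thm:cut}
For each $d\ge3$ there are constants $0<c<C$ such that with high probability
\[
c\,n^{3/5}\le2\sqrt{d-1}\,n-\SDP(G_{n,d})\le C\,n^{3/5}\,.
\]
\end{theorem}

These theorems settle both refutation problems of~\cite{BKM} at degree two.

\begin{corollary}\label{cor}
Fix $d\ge3$. With high probability, degree-two sum-of-squares
\begin{enumerate}
\item refutes $k$-colorability of $G_{n,d}$, for fixed $k\ge3$, if and only if $d\ge4(k-1)^2-1=4d_{\mathrm{KS}}-5$;
\item refutes a partition into $k$ groups with a fraction $\tau/k$ of the edges inside groups, for fixed $k\ge2$ and $0\le\tau<1$, if and only if $(k-\tau)/(1-\tau)\le\kappa_d$.
\end{enumerate}
\end{corollary}

\textbf{Related work.} Coja-Oghlan~\cite{CO} showed that $\vartheta(\overline{G_{n,d}})$ has order $\sqrt d$. Banks and Trevisan~\cite{BT} extended~\eqref{eq:bkm} to vector colorings of sparse Erd\H os--R\'enyi graphs, again with an additive gap, and Potechin and Xu~\cite{PX} proved sharp bounds for dense random graphs. The leading term in Theorem~\ref{thm:cut} is due to Montanari and Sen~\cite{MS}, so in part~(2) of the corollary only the case of equality is new. Evidence that stronger algorithms cannot substantially improve on spectral certificates appears in~\cite{MRX,BBKMW}.

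The exponent $2/5$ comes from physics. Hastings~\cite{Ha} and Aspelmeier and Moore~\cite{AsM} predicted it for fully connected spin glasses with infinitely many spin components. Braun and Aspelmeier~\cite{BA} studied the same condensation numerically on regular graphs. For dense instances there is recent rigorous work. Bhardwaj and Narayanan~\cite{BN} bound the rank of optimal max-cut solutions. Esfandiari and Hajiaghayi~\cite{EH} find the rank and the first correction to the value for orthogonally invariant matrices. A graph of bounded degree has no such invariance, and $\vartheta$ imposes in addition an exact constraint on every edge.

We rely on two deep results about $G_{n,d}$: the local law of Huang and Yau~\cite{HY} and the optimal eigenvalue rigidity of Huang, McKenzie and Yau~\cite{HMY}. Our resolvent estimates use the local resampling method of~\cite{BHY,HY,HMY}. The main new step applies switchings to the optimizer of a semidefinite program, for which there is no formula, by using convexity.

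\section{Colorings, Cuts, and the Resolvent}

Throughout, $G=G_{n,d}$ and
\[
q=d-1\,,\qquad\lambda=2\sqrt q\,,\qquad\rho_d=\lambda/d\,,\qquad L=A+\lambda I\,,\qquad\delta=n^{-1/5}\,.
\]
The letters $c,C$ denote positive constants that depend only on $d$ and may change from line to line. The all-ones matrix is $\J$. We write $|\cdot|$ for the Euclidean or Frobenius norm, and $\|u\|_s=(\frac1n\sum_i|u_i|^s)^{1/s}$ for the normalized $s$-norm of a function on the vertices.

\subsection{Background on the Lov\'asz function}

The number $\vartheta(\overline G)$ is the least $\kappa$ for which there are unit vectors $v_i$ with $\ip{v_i}{v_j}=-1/(\kappa-1)$ on every edge. Call $\Omega\succeq0$ a \emph{stress} if $\Omega_{ij}=0$ for all distinct non-adjacent $i,j$. By duality, $\vartheta(\overline G)$ is the maximum of $\ip\Omega\J/\tr\Omega$ over nonzero stresses. For $\rho>0$ define
\[
\Lambda_\rho(\Omega)=\tr\Omega-\rho\sum_{i\ne j}\Omega_{ij}\,.
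\]
Then
\begin{equation}\label{eq:dual}
\Lambda_\rho(\Omega)\ge-\epsilon\tr\Omega\ \text{ for every stress}\quad\Longrightarrow\quad\vartheta(\overline G)\le1+(1+\epsilon)/\rho\,.
\end{equation}

Imposing the edge constraint only on average gives the relaxation
\[
\hat\vartheta(\overline G)=1+dn/\SDP(G)\le\vartheta(\overline G)\,.
\]
By~\cite[Theorems 3 and 4]{BKM}, the two refutations in Corollary~\ref{cor} exist if and only if $\vartheta>k$ and $\hat\vartheta>(k-\tau)/(1-\tau)$ respectively. Now $1+\sec(\pi/g)\le3$, and for integers $d,k\ge3$ we have $\kappa_d\ge k$ if and only if $d\ge4(k-1)^2-1$. So the corollary follows from the two theorems.

\subsection{Facts about random regular graphs}

Let $R(z)=(A+zI)^{-1}$. The \emph{star} of a vertex $o$ consists of the \emph{center} $o$ and its $d$ neighbors, the \emph{leaves}. We write $Y[o]$ for the block of a matrix $Y$ indexed by this star. We use four known facts. The first two hold with probability $1-O(n^{-1+a})$ for any fixed $a>0$.

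\begin{itemize}
\item[(F1)] \cite[Theorem 1.1]{HMY} For $2\le i\le n$, the $i$th largest eigenvalue of $A$ is within
$O(n^{-2/3+a}\min(i,n+1-i)^{-1/3})$
of the point above which the Kesten--McKay measure on $[-\lambda,\lambda]$ has mass $i/n$.
\item[(F2)] \cite[Theorem 4.2 and Section 2]{HY} Uniformly for $|z|\le2d$ and $|\operatorname{Im}z|\ge n^{-1+a}$, all entries of $R(z)$ are $O(1)$. For all but $n^a$ vertices $o$, the block $R(z)[o]$ is within $o(1)$ of the corresponding block for the infinite $d$-regular tree.
\item[(F3)] \cite[Theorem 2.19]{Wo} In the configuration model, let $Z$ be a random variable that changes by $O(1)$ when two edges are switched. Then $\Pr[|Z-\E Z|>x]\le2e^{-cx^2/n}$. The model gives a simple graph with probability at least $c$, and that graph is then uniform.
\item[(F4)] For each $\eta>0$ there is an $\alpha>0$ such that, with high probability, every subgraph with $s\le\alpha n$ vertices has at most $(1+\eta)s$ edges. (The expected number of vertex sets of size $s$ violating this is at most $(C(s/n)^\eta)^s$.)
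\end{itemize}
Let $\good$ be the event that (F1) and (F2) hold with $a=0.01$, so $\Pr[\good^c]=o(\delta^4)$. We write $\E_\good Y=\E[Y\mathbf1_\good]$ and $\|Y\|_{L^s}=(\E_\good|Y|^s)^{1/s}$.

Fix $\gamma\in(0,1]$, and set
\[
t=\gamma\delta\,,\qquad z_t=\lambda+t^2\,,\qquad\disc=\{z\in\mathbb C:|z-z_t|\le t^2/2\}\,.
\]
Thus $z_\delta$ is the case $\gamma=1$. The constants $c,C$ never depend on $\gamma$, but we take $n$ large in terms of $\gamma$.

Let $p=p(z)=(z+\sqrt{z^2-4q})/2$, so that $z=p+q/p$, and let $m(z)=p/(p^2-1)$. On the infinite tree, the star block of the resolvent is $T(z)=P(z)^{-1}$, where
\[
P(z)=\begin{pmatrix}z&\mathbf1^\top\\ \mathbf1&pI_d\end{pmatrix}.
\]
The entries of $T$ are $m$ on the diagonal, $-m/p$ between the center and a leaf, and $m/p^2$ between two leaves. On $\disc$ we have $p=\sqrt q+O(t)$. At $z_t$, the numbers $p'$, $-p''$ and $p'''$ are positive, of orders $t^{-1}$, $t^{-3}$ and $t^{-5}$.

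On $\good$ the nontrivial eigenvalues have modulus at most $\lambda+o(\delta^2)$. Also, the eigenvalue counting function is within $O(n^{2a})$ of $n$ times the Kesten--McKay distribution function, whose density vanishes like a square root at $\pm\lambda$. Integrating by parts gives, for $z\in\disc$,
\begin{equation}\label{eq:traces}
\|R(z)\|_\op\le Ct^{-2}\,,\qquad\tfrac1n\tr R(z)=m(z)+o(\delta^2)\,,\qquad|R(z)|^2\le Cn/t\,.
\end{equation}
Moving $z$ by $n^{-1+a}$ changes $R(z)$ by $O(n^{-1+a}t^{-4})=o(1)$ in operator norm. Hence (F2) holds on all of $\disc$.

\subsection{Stars and rearrangements}\label{sec:stars}

Given $G$, choose $2d$ stars independently, each with a uniform center and a uniform ordering of its leaves. Index them by $\mathbb Z_{2d}$, and let $S$ be the list of their vertices. They are disjoint with probability $1-O(1/n)$.

A \emph{rearrangement} is a fixed permutation $\pi$ of the $2d^2$ leaf positions. If the stars are disjoint, detach each leaf from its center and attach it to the center prescribed by $\pi$. This gives a simple $d$-regular graph $G^\pi$, again with $2d$ disjoint stars. The operation is a bijection, so it preserves the joint law of the graph and its stars. If the stars overlap we do nothing. A superscript $\pi$ marks quantities computed in $G^\pi$.

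We also write $P$ for the block-diagonal matrix on $S$ with one copy of $P(z)$ for each star. The matrix $\Delta=A^\pi-A$ is supported on $S\times S$, and $P^\pi=P+\Delta$. Put $E=R_{SS}-P^{-1}$.

The following three lemmas are proved in the Appendix. The first is deterministic. It says that star blocks are controlled by one average, together with the entries that vanish on the tree.

\begin{lemma}\label{lem:flux}
Let $G\in\good$, $z\in\disc$ and $1<s<\infty$. For each $o$ let $Y_o$ be a complex symmetric matrix indexed by the star of $o$. Suppose their diagonal entries are $(Y_o)_{ii}=y_i$ for a single vector $y$, with mean $\bar y$. Let $\omega_o$ be the largest modulus of an entry of $PY_oP$, excluding the diagonal entries at leaves. Then
\[
\big\|(|Y_o|)_o\big\|_s\le C_s\big(|\bar y|+\|\omega\|_s\big)\,.
\]
\end{lemma}

The second improves (F2) in mean square. Its proof adapts the Ward-type bound of~\cite{HMY} for two neighbors of a deleted vertex.

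\begin{lemma}\label{lem:local}
At $z=z_t$ we have $\|E\|_{L^2}\le C(nt)^{-1/2}$. Moreover, let $T_k=(-1)^{k-1}T^{(k-1)}(z_t)/(k-1)!$. Then for uniform $o$ and $1\le k\le4$,
\[
\big\|R(z_t)^k[o]-T_k\big\|_{L^2}\le Ct^{2-2k}(nt)^{-1/2}\,.
\]
\end{lemma}

\begin{lemma}\label{lem:third}
For independent uniform vertices $i,j$, we have $\|(R(z_t)^2)_{ij}\|_{L^3}\le C\gamma^{-5/2}$.
\end{lemma}

\section{Constructing a Vector Coloring with the Resolvent}\label{sec:upper}

In this section we prove the upper bounds. We first build vectors that satisfy the edge constraints in mean square. We then use duality to show that the constraints can be met exactly, at a cost quadratic in the error.

Let $I_{\rm leaf}$ be the projection onto the leaves of a star, and define
\[
\Phi=\frac{q}{d\,m(\lambda)^2}\,T(\lambda)\,I_{\rm leaf}\,T(\lambda)\,.
\]
This matrix has unit diagonal, its center--leaf entries are $-\rho_d$, and its leaf block is positive definite.

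\begin{lemma}\label{lem:approx}
With high probability there is a matrix $U$, whose rows $u_i$ are unit vectors, such that $Y=UU^\top$ satisfies
\begin{equation}\label{eq:approx}
\max\{\ip LY,0\}+|LU|^2+\sum_o|Y[o]-\Phi|^2\le C\delta^2n\,.
\end{equation}
\end{lemma}

\begin{proof}
Take $t=\delta$ and $R=R(z_\delta)$. Since $T''=-p''TI_{\rm leaf}T+2TP'TP'T$, we have $T_3=m_3(\Phi+O(\delta))$ for a positive scalar $m_3$ of order $\delta^{-3}$. Let $U_0=m_3^{-1/2}R^{3/2}$ and $Y_0=U_0U_0^\top$. By Lemma~\ref{lem:local}, Markov's inequality and~\eqref{eq:traces}, with probability at least $1/2$,
\[
\sum_o|Y_0[o]-\Phi|^2\le C\delta^2n\qquad\text{and}\qquad|R^{-1/2}U_0|^2=m_3^{-1}\tr R^2\le C\delta^2n\,.
\]
Normalize the rows of $U_0$ to get $U$. Then $|Y[o]-\Phi|\le C|Y_0[o]-\Phi|$ and $|U-U_0|^2\le C\delta^2n$. Hence $|R^{-1/2}U|^2\le C\delta^2n$. As $R^{-1}=L+\delta^2I$, this bounds the first two terms of~\eqref{eq:approx}.

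The minimum over unit vectors of the left side of~\eqref{eq:approx} makes sense for multigraphs, if neighbors are listed with multiplicity. It changes by $O(1)$ under a switching. Since $\delta^2n\gg\sqrt n$, (F3) raises the probability from $1/2$ to $1-o(1)$.
\end{proof}

We have $\lambda n-\SDP(G)\le\ip LY$, so the upper bound in Theorem~\ref{thm:cut} follows. For $\vartheta$ we must handle every stress. We begin with those whose entries are bounded.

\begin{lemma}\label{lem:light}
Assume $\good$ and~\eqref{eq:approx}. Let $\Omega$ be a stress with $h_i=\sqrt{\Omega_{ii}}\le M$ for all $i$, and let $\bar h$ be the mean of $h$. Then
\[
\Lambda_{\rho_d}(\Omega)\ge c\sum_i(h_i-\bar h)^2-CM^2\delta^2n\,.
\]
\end{lemma}

\begin{proof}
By continuity we may assume that all $h_i>0$. For $j\sim i$ put $\eta_{ij}=\Omega_{ij}-h_i^2/\lambda$, and let
\[
Q=\sum_i\sum_{j\sim i}\eta_{ij}^2/h_i^2\,.
\]
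Note that $|\eta_{ij}|/h_i\le2M$. The matrix $\diag(h)^{-1}\Omega\diag(h)^{-1}$ has its spectrum in $[0,d+1]$, so $(d+1)\Omega\succeq\Omega\diag(h)^{-2}\Omega$. Therefore
\[
(d+1)\ip\Omega Y\ge\sum_i\frac{|(\Omega U)_i|^2}{h_i^2}
=\sum_i\Big|\frac{h_i}{\lambda}(LU)_i+\sum_{j\sim i}\frac{\eta_{ij}}{h_i}u_j\Big|^2\,.
\]
By~\eqref{eq:approx}, the leaf block of $Y[i]$ is at least $cI$ for all but $C\delta^2n$ vertices $i$. Using $|x+y|^2\ge\frac12|y|^2-|x|^2$, we get
\begin{equation}\label{eq:light}
\ip\Omega Y\ge cQ-CM^2\delta^2n\,.
\end{equation}

On an edge we have $h_i^2-h_j^2=\lambda(\eta_{ji}-\eta_{ij})$, so $|h_i-h_j|\le\lambda(|\eta_{ij}|/h_i+|\eta_{ji}|/h_j)$. The spectral gap then gives $\sum_i(h_i-\bar h)^2\le CQ$. It follows that $\Omega'=\Omega-(\bar h^2/\lambda)L$ satisfies $|\Omega'|^2\le CM^2Q$. Since $\Lambda_{\rho_d}(L)=0$,
\begin{align*}
\ip\Omega Y-\Lambda_{\rho_d}(\Omega)
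&=\frac{\bar h^2}{\lambda}\ip LY+\sum_i\Omega'_{ii}(Y_{ii}-1)+\sum_i\sum_{j\sim i}\Omega'_{ij}(Y_{ij}+\rho_d)\\
&\le CM^2\delta^2n+CM\delta\sqrt{nQ}\,.
\end{align*}
Together with~\eqref{eq:light}, this gives $\Lambda_{\rho_d}(\Omega)\ge cQ-CM^2\delta^2n$, and the lemma follows.
\end{proof}

Next we treat stresses with small support, which is where odd cycles matter. The use of (F4) on a small exceptional set goes back to~\cite{Lu,AcM}, and the reduction along long paths is familiar from circular coloring~\cite{GGH}. Set
\[
\rho=\min\{\rho_d,\cos(\pi/g)\}\,.
\]

\begin{lemma}\label{lem:heavy}
There are constants $\alpha,g_0>0$ such that the following holds with high probability. Let $K$ be the set of vertices on cycles of length at most $g_0$. Every stress with at most $\alpha n$ nonzero diagonal entries satisfies
\[
\Lambda_\rho(\Omega)\ge c\sum_{i\notin K}\Omega_{ii}\,.
\]
\end{lemma}

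\begin{proof}
Fix $\nu>0$ with $\rho_d<\nu^2<1$. Let $\nu_i=1$ on $K$ and $\nu_i=\nu$ elsewhere. It is enough to find unit vectors $w_i\in\R^3$ on the support of $\Omega$, with $\ip{w_i}{w_j}=-\rho/(\nu_i\nu_j)$ on its edges. For then
\[
0\le\sum_{i,j}\Omega_{ij}\nu_i\nu_j\ip{w_i}{w_j}=\Lambda_\rho(\Omega)-(1-\nu^2)\sum_{i\notin K}\Omega_{ii}\,.
\]

All the prescribed angles lie in $[\theta,\pi-\theta]$, where $\theta=\arccos(\rho_d/\nu^2)>0$. Let $g_0=2\lceil\pi/2\theta\rceil$. We claim that a path with at least $g_0$ edges can be filled in, whatever unit vectors are given at its ends. Start from an end vector $w$. One step through a prescribed angle can either land on the equator $w^\perp$, or reduce the distance to it by at least $\theta$. (For an obtuse angle, step through its supplement and negate.) So we can be on the equator after any number of steps that is at least $g_0/2$. By rotating about $w$, we can be at any chosen point of it. Doing this from both ends, we meet at a vector orthogonal to both end vectors. This proves the claim.

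Take $\alpha$ from (F4) with $\eta=1/(3g_0)$. We build the vectors on any subgraph with $s\le\alpha n$ vertices, by induction on $s$. We may assume that the subgraph is connected. A vertex of degree at most one can be removed and then restored, so assume there is none.

Suppose the subgraph is a cycle of length $\ell$. If $\ell>g_0$, the claim applies. Otherwise the cycle lies in $K$. Vectors on the equator achieve inner product $-1$ on all its edges if $\ell$ is even, and $-\cos(\pi/\ell)\le-\rho$ if $\ell$ is odd. Tilting them all toward the pole raises this to $-\rho$.

If the subgraph is not a cycle, suppress its vertices of degree two. The result has minimum degree at least three and at most $\eta s$ more edges than vertices, so it has at most $3\eta s$ edges. One of them stands for a path, possibly closed, with at least $1/(3\eta)=g_0$ edges. Remove the interior of this path and restore it using the claim.
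\end{proof}

We now split an arbitrary stress into one of each kind. We use a slowly varying cutoff, as in the IMS localization formula~\cite{CFKS}.

\begin{proof}[Proof of Theorem~\ref{thm:col}, given Theorem~\ref{thm:cut}]
The lower bounds follow from the odd cycle and from $\vartheta\ge\hat\vartheta$. For the upper bounds, assume the events above. Assume also that $|K|\le\log n$, which holds with high probability. We show that every stress satisfies
\begin{equation}\label{eq:all}
\Lambda_\rho(\Omega)\ge\big(c(\rho_d-\rho)-C\delta^2\big)\sum_{i\notin K}\Omega_{ii}\,.
\end{equation}
If $\rho=\rho_d$, then~\eqref{eq:all} and~\eqref{eq:dual} give $\vartheta\le\kappa_d+C\delta^2$. If $\rho<\rho_d$, then $g$ has one of finitely many values, so $\rho_d-\rho\ge c$. The right side of~\eqref{eq:all} is then nonnegative, and $\vartheta\le1+\sec(\pi/g)$.

Let $h_i=\sqrt{\Omega_{ii}}$. If $h$ vanishes off $K$, then Lemma~\ref{lem:heavy} gives~\eqref{eq:all}. Otherwise scale so that $\sum_{i\notin K}h_i^2=n$. Let $K^+$ consist of $K$ and its neighbors. Fix $M_0\ge4$ with $M_0^{-2}\le\alpha/2$, and let $M=M_0e^w$ for a large constant $w$. Define
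\[
\phi_i=\frac\pi2\quad(i\in K^+)\,,\qquad
\phi_i=\frac\pi2\min\Big\{1,\frac{\log_+(h_i/M_0)}{w}\Big\}\quad(i\notin K^+)\,.
\]
Consider the stresses $\Omega^\lo_{ij}=\Omega_{ij}\cos\phi_i\cos\phi_j$ and $\Omega^\hi_{ij}=\Omega_{ij}\sin\phi_i\sin\phi_j$. Since $|\Omega_{ij}|\le h_ih_j$,
\[
\Lambda_\rho(\Omega)\ge\Lambda_\rho(\Omega^\lo)+\Lambda_\rho(\Omega^\hi)-\sum_{\text{edges }ij}h_ih_j(\phi_i-\phi_j)^2\,.
\]

Let $b$ be the sum of $h_i^2$ over those $i\notin K$ with $h_i>M_0$. An edge that avoids $K^+$ and has $h_i\ge h_j$ contributes to the last sum only if $h_i>M_0$. It then contributes at most $Cw^{-2}h_ih_j\log^2(h_i/h_j)\le Cw^{-2}h_i^2$. An edge that meets $K^+$ contributes only if one end lies in $K^+\setminus K$, where $h\le\sqrt n$, and the other has $h<M$. So the last sum is at most $Cb/w^2+CM\sqrt n\log n$.

Lemma~\ref{lem:heavy} applies to $\Omega^\hi$. Lemma~\ref{lem:light} applies to $\Omega^\lo$, whose diagonal entries have square roots $h_i\cos\phi_i\le M$, with mean at most $1$. Also $\Lambda_\rho=(1-\rho/\rho_d)\tr+(\rho/\rho_d)\Lambda_{\rho_d}$ and $\rho/\rho_d\ge1/2$. Therefore
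\[
\Lambda_\rho(\Omega^\lo)+\Lambda_\rho(\Omega^\hi)\ge c\sum_{i\notin K}\Big(h_i^2\sin^2\phi_i+(h_i\cos\phi_i-1)_+^2+(\rho_d-\rho)h_i^2\cos^2\phi_i\Big)-CM^2\delta^2n\,.
\]
When $h_i>M_0$, one of the first two terms in the summand is at least $h_i^2/8$. So the right side is at least $cb+c(\rho_d-\rho)n-CM^2\delta^2n$, with $c,C$ independent of $w$. Choosing $w$ large enough to absorb $Cb/w^2$ proves~\eqref{eq:all}.
\end{proof}

\section{Beating the Spectral Bound with Switchings}\label{sec:lower}

It remains to prove the lower bound in Theorem~\ref{thm:cut}. A solution very close to the spectral bound must live mostly on few eigenvectors, and this makes the vectors at two random vertices noticeably correlated. We will use switchings to show that the unit-length constraints forbid so much correlation.

Fix a small $\gamma$, and suppose that $\Pr[\SDP(G)\ge(\lambda-t^2/2)n]$ does not tend to zero. By (F3), along a subsequence,
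\begin{equation}\label{eq:hyp}
\SDP(G)\ge(\lambda-t^2)n
\end{equation}
with probability $1-o(\delta^4)$. We include~\eqref{eq:hyp} in the event $\good$. We will reach a contradiction when $\gamma$ is below a constant depending only on $d$. Since $t^2n=\gamma^2n^{3/5}$, this proves the theorem.

\subsection{A regularized program}

We add to the dual of $\SDP(G)$ the barrier used in~\cite{BSS}. Let $\beta=t^2/\delta=\gamma^2\delta$. For diagonal $D$ with $A+D\succ0$, put
\[
\Psi_G(D)=\tr D+\beta\tr(A+D)^{-1}\,,\qquad\psi(G)=\min\Psi_G\,.
\]
The minimum is attained, because $\Psi_G$ blows up at the boundary and at infinity. From now on $D$ is the minimizer, and
\[
H=(A+D)^{-1}\,,\qquad V=\sqrt\beta\,H\,,\qquad X=V^2\,.
\]
Stationarity says that $X_{ii}=1$, so the rows $v_i$ of $V$ are unit vectors. The diagonal of $(A+D)X=\sqrt\beta\,V$ shows that $0<D_{ii}\le d+1$. For any feasible $D'$, the resolvent identity gives
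\begin{equation}\label{eq:convex}
\Psi_G(D')-\Psi_G(D)=\tr\big[X(D'-D)(A+D')^{-1}(D'-D)\big]\ge\frac{|D'-D|^2}{\|A+D'\|_\op}\,.
\end{equation}
In particular the minimizer is unique.

Adding $\|\Delta\|_\op$ to the entries of $D$ on $S$ gives a feasible point for $G^\pi$, of value at most $\psi(G)+C$. By symmetry and~\eqref{eq:convex}, every graph and every rearrangement satisfy
\begin{equation}\label{eq:stable}
|\psi(G^\pi)-\psi(G)|\le C\,,\qquad|D^\pi-D|\le C\,.
\end{equation}

The hypothesis~\eqref{eq:hyp} forces $H$ to look locally like the resolvent of the tree. The proof is in the Appendix.

\begin{lemma}\label{lem:opt}
Let $W=V-\sqrt\beta\,R(z_t)$. For small $\gamma$ and uniform $o$,
\[
\|D_{oo}-\lambda\|_{L^2}\le C\delta\,,\qquad
\|H_{SS}-P(\lambda)^{-1}\|_{L^1}\le C\delta\,,\qquad
\E_\good|(A+z_tI)^{1/2}W|^2\le Ct^2n\,.
\]
\end{lemma}

\subsection{Random pairs of vectors are nearly orthogonal}

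The next lemma is the main step.

\begin{lemma}\label{lem:key}
For independent uniform vertices $o,o'$, we have $\E|X_{oo'}|\le C\delta$.
\end{lemma}

\begin{proof}
Write $Y\approx Y'$ if $\E|Y-Y'|\le C\delta$. All the differences compared below are bounded, by~\eqref{eq:stable} and because the $v_i$ are unit vectors. So we may ignore $\good^c$, and we may condition on the stars being disjoint. In this proof $P=P(\lambda)$, which is positive definite.

\emph{Step 1: an identity at each star.} The matrix $\Gamma=PX_{SS}P$ is the Gram matrix of the following vectors. For a center $o$ and a leaf $x$ of its star,
\[
f_x=\sqrt q\,v_x+v_o\,,\qquad f_o=\lambda v_o+\sum_{y\sim o}v_y=\sqrt\beta\,e_o-(D_{oo}-\lambda)v_o\,.
\]
For $i\in S$, Lemma~\ref{lem:opt} gives $\ip{f_o}{v_i}=\beta H_{oi}-(D_{oo}-\lambda)X_{oi}\approx0$. So every entry of $\Gamma$ that involves a center is $\approx0$. Summing over the leaves of $o$, and using $|v_i|=1$,
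\begin{equation}\label{eq:sumf}
\sum_xf_x=\sqrt q\,f_o-(q-1)v_o\,,\qquad\sum_x|f_x|^2=(q-1)^2+2\sqrt q\,\ip{f_o}{v_o}\,.
\end{equation}
Hence the leaves of each star satisfy
\begin{equation}\label{eq:star}
\sum_{x\ne y}\ip{f_x}{f_y}\approx0\,.
\end{equation}

Let $\bar v=\frac1n\sum_iv_i$. Since $A\mathbf1=d\mathbf1$, on $\good$ we have $|\bar v|\le n^{-1/2}(|(A+z_tI)^{1/2}W|+\sqrt\beta)$. Thus $|\bar v|\approx0$. Given $G$ and all stars but one, the mean of $f_y$ at a leaf $y$ of the remaining star is $(\sqrt q+1)\bar v+O(1/n)$. So if $x$ and $y$ are leaves of different stars,
\begin{equation}\label{eq:mean}
\E\big[\ip{f_x}{f_y}\bigm|G,\text{ all stars except that of }y\big]\approx0\,.
\end{equation}

\emph{Step 2: the effect of a rearrangement.} Let $\Sigma_\pi$ be the sum of $\ip{f_x}{f_y}$ over ordered pairs of distinct leaves that share a star in $G^\pi$. The vectors here are those of $G$. With $a_0=m(\lambda)/q>0$, we claim that every rearrangement satisfies
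\begin{equation}\label{eq:linear}
\psi(G^\pi)-\psi(G)\approx a_0\Sigma_\pi\,.
\end{equation}

Suppose first that $|H_{SS}-P^{-1}|$ is below a small constant. The Schur complement of $A^\pi+D$ on $S$ is $H_{SS}^{-1}+\Delta$, which is close to $P^\pi\succ0$. So $D$ is feasible for $G^\pi$, and
\[
(A^\pi+D)^{-1}-H=H_{\cdot S}H_{SS}^{-1}\big[(H_{SS}^{-1}+\Delta)^{-1}-H_{SS}\big]H_{SS}^{-1}H_{S\cdot}\,.
\]
Taking traces and using $\psi(G^\pi)\le\Psi_{G^\pi}(D)$, we get
\[
\psi(G^\pi)-\psi(G)\le\ip{(P^\pi)^{-1}-P^{-1}}{\Gamma}+C|H_{SS}-P^{-1}|\,.
\]
By~\eqref{eq:stable}, this holds with a larger $C$ even when $|H_{SS}-P^{-1}|$ is not small.

The two inverses have the same diagonal. Between distinct leaves, each has entry $a_0$ if they share a star and $0$ otherwise. By Step~1, the inner product is therefore $\approx a_0(\Sigma_\pi-\Sigma_{\rm id})\approx a_0\Sigma_\pi$. Thus the positive part of
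\[
Y=\psi(G^\pi)-\psi(G)-a_0\Sigma_\pi
\]
has mean at most $C\delta$.

On the other hand $\E\psi(G^\pi)=\E\psi(G)$, and each term of $\Sigma_\pi$ has mean $O(\delta)$. For leaves from different stars of $G$ this is~\eqref{eq:mean}. For leaves from the same star it follows from~\eqref{eq:star}, since the leaves are uniformly ordered. So $|\E Y|\le C\delta$, and $\E|Y|=2\E Y_+-\E Y\le C\delta$. This proves~\eqref{eq:linear}.

\emph{Step 3: reaching one graph in two ways.} Let $\pi$ move the $k$th leaf of star $i$ to star $i+k$, for $0\le k<d$. Each new star takes its leaves from $d$ distinct old stars, at most one of which is star $0$ or star $d$. Let $\mathcal F$ be generated by $G$ and the stars $0$ and $d$. By~\eqref{eq:mean}, $\E[\Sigma_\pi\mid\mathcal F]\approx0$. So~\eqref{eq:linear} gives
\[
\E[\psi(G^\pi)\mid\mathcal F]\approx\psi(G)\,.
\]

Now let $\sigma$ exchange one leaf of star $0$ with one leaf of star $d$. The graph $G^\sigma$ with its stars has the same law as $G$ with its stars. Moreover $G^\sigma$ and its stars $0$ and $d$ also generate $\mathcal F$. We obtain $G^\pi$ from $G^\sigma$ by the rearrangement $\pi\sigma^{-1}$, which has the property just noted for $\pi$. Hence also
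\[
\E[\psi(G^\pi)\mid\mathcal F]\approx\psi(G^\sigma)\,.
\]
It follows that $\psi(G^\sigma)\approx\psi(G)$, and so $\Sigma_\sigma\approx0$ by~\eqref{eq:linear}.

Let $o,o'$ be the centers of stars $0$ and $d$. Summing over the $d^2$ choices of $\sigma$, and using~\eqref{eq:star} and~\eqref{eq:sumf}, we obtain
\[
0\approx\sum_\sigma\Sigma_\sigma\approx4q\,\Big\langle\sum_{x\sim o}f_x,\sum_{y\sim o'}f_y\Big\rangle\approx4q(q-1)^2X_{oo'}\,.\qedhere
\]
\end{proof}

\subsection{Completing the proof}

Lemma~\ref{lem:key} controls only a first moment, so a few large entries of $X$ could escape it. Non-backtracking walks give the extra integrability that we need.

\begin{lemma}\label{lem:holder}
On $\good$, every $u\in\R^n$ satisfies
\[
\|u\|_{3/2}\le C\big(\|u\|_1+\|(A+z_tI)^{1/2}u\|_2\big)\,.
\]
\end{lemma}

\begin{proof}
Let $b$ be the sum in parentheses, and let $w_i=|u_i|$. The matrix $Q=z_tI-A+d\J/n$ is positive semidefinite and has bounded norm. Since $-w^\top Aw\le u^\top Au$, we have $w^\top Qw\le Cb^2n$. Hence $\|Qw\|_2\le Cb$, and so $\|(A-z_tI)w\|_2\le Cb$.

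Let $A^{(\ell)}$ count the non-backtracking walks of length $\ell$. It is a polynomial in $A$, and the value of this polynomial at $\lambda$ is $(\ell+1-(\ell-1)/q)\,q^{\ell/2}$ (see~\cite[Section 3]{BKM}). So for fixed $\ell$,
\[
\|A^{(\ell)}w\|_{3/2}\le\big((\ell+1)q^{\ell/2}+o(1)\big)\|w\|_{3/2}+C_\ell\, b\,.
\]
The entries of $A^{(\ell)}$ are nonnegative integers, so $(A^{(\ell)}w)^{3/2}\ge A^{(\ell)}(w^{3/2})$ at every vertex. Its column sums are at least $q^\ell$, so the left side above is at least $q^{2\ell/3}\|w\|_{3/2}$. Now choose $\ell$ with $q^{\ell/6}\ge2(\ell+1)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:cut}]
Let $j$ be a uniform vertex and $F=R(z_t)^2$. We have $Xe_j=Vv_j=Wv_j+\sqrt\beta\,R(z_t)v_j$, so on $\good$
\[
\|(A+z_tI)^{1/2}Xe_j\|_2\le n^{-1/2}\big(|(A+z_tI)^{1/2}W|+C\sqrt\beta/t\big)\,.
\]
By Lemma~\ref{lem:opt} the right side has mean at most $C\delta$. Lemmas~\ref{lem:key}, \ref{lem:holder} and~\ref{lem:third} now give
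\begin{equation}\label{eq:small}
\E_\good\|Xe_j\|_{3/2}\le C\delta\,,\qquad\E_\good\|Fe_j\|_3\le C\gamma^{-5/2}\,.
\end{equation}

Let $\Pi$ be the spectral projection of $A+z_tI$ onto $[0,C_1t^2]$. If $C_1$ is a large constant, Lemma~\ref{lem:opt} shows that with probability at least $1/2$ both $\good$ and $|(I-\Pi)W|\le\sqrt n/4$ hold. Also $|V-W|^2=\beta|R(z_t)|^2\le C\gamma n\le n/16$ for small $\gamma$. Since $|V|=\sqrt n$, on this event $|\Pi V|\ge\sqrt n/2$. Consequently
\[
\sum_j(XF)_{jj}=|R(z_t)V|^2\ge ct^{-4}n\,,\qquad\sum_j(XF)_{jj}^2\le|FV|^2\le Ct^{-8}n\,,
\]
where the second bound uses $(XF)_{jj}=\ip{v_j}{(FV)_j}$. By Cauchy--Schwarz, at least $cn$ vertices have $(XF)_{jj}\ge ct^{-4}$. So with probability at least $c$, the event $\good$ holds and H\"older's inequality gives
\[
\|Xe_j\|_{3/2}\,\|Fe_j\|_3\ge\frac{(XF)_{jj}}n\ge\frac c{nt^4}=c\,\gamma^{-4}\delta\,.
\]
By~\eqref{eq:small} and Markov's inequality, the left side is at most $C\gamma^{-5/2}\delta$ on part of this event. Thus $\gamma^{3/2}\ge c$, which is false for small $\gamma$.
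\end{proof}

We finish with the heuristic behind the exponent, which is that of~\cite{AsM}. A solution built from the lowest $r$ eigenvectors loses $(r/n)^{2/3}$ per vertex, because of the spread of their eigenvalues. It violates the constraints by about $r^{-1/2}$, and repairing this costs $1/r$. The two losses balance at $r=n^{2/5}$. We expect the rescaled corrections in Theorems~\ref{thm:col} and~\ref{thm:cut} to converge to constants, but we have not proved this. The error in~\eqref{eq:linear} has the same order as the main term.

\begin{thebibliography}{99}
\bibitem{AcM} D. Achlioptas and C. Moore. The chromatic number of random regular graphs. In \emph{Proc. RANDOM}, 2004.
\bibitem{AsM} T. Aspelmeier and M. A. Moore. Generalized Bose--Einstein phase transition in large-$m$ component spin glasses. \emph{Phys. Rev. Lett.} 92, 2004.
\bibitem{BBKMW} A. S. Bandeira, J. Banks, D. Kunisky, C. Moore, and A. S. Wein. Spectral planting and the hardness of refuting cuts, colorability, and communities in random graphs. In \emph{Proc. COLT}, 2021.
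\bibitem{BKM} J. Banks, R. Kleinberg, and C. Moore. The Lov\'asz theta function for random regular graphs and community detection in the hard regime. \emph{SIAM J. Comput.} 48, 2019. Numbering follows the 2017 arXiv version.
\bibitem{BT} J. Banks and L. Trevisan. Vector colorings of random, Ramanujan, and large-girth irregular graphs. arXiv:1907.02539.
\bibitem{BSS} J. Batson, D. A. Spielman, and N. Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.} 41, 2012.
\bibitem{BHY} R. Bauerschmidt, J. Huang, and H.-T. Yau. Local Kesten--McKay law for random regular graphs. \emph{Comm. Math. Phys.} 369, 2019.
\bibitem{BN} A. Bhardwaj and V. Narayanan. Optimal solution ranks in the Max-Cut semidefinite relaxation. arXiv:2610.34324.
\bibitem{BA} A. Braun and T. Aspelmeier. The $m$-component spin glass on a Bethe lattice. arXiv:cond-mat/0605465.
\bibitem{CO} A. Coja-Oghlan. The Lov\'asz number of random graphs. \emph{Combin. Probab. Comput.} 14, 2005.
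\bibitem{CEH} A. Coja-Oghlan, C. Efthymiou, and S. Hetterich. On the chromatic number of random regular graphs. \emph{J. Combin. Theory Ser. B} 116, 2016.
\bibitem{CFKS} H. L. Cycon, R. G. Froese, W. Kirsch, and B. Simon. \emph{Schr\"odinger Operators}. Springer, 1987.
\bibitem{EH} H. Esfandiari and M. Hajiaghayi. Optimal rank and stability of random semidefinite programs. arXiv:2612.48601.
\bibitem{Fr} J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195, 2008.
\bibitem{GGH} A. Galluccio, L. A. Goddyn, and P. Hell. High-girth graphs avoiding a minor are nearly bipartite. \emph{J. Combin. Theory Ser. B} 83, 2001.
\bibitem{Ha} M. B. Hastings. Ground state and spin-glass phase of the large-$N$ infinite-range spin glass via supersymmetry. \emph{J. Stat. Phys.} 99, 2000.
\bibitem{HMY} J. Huang, T. McKenzie, and H.-T. Yau. Optimal eigenvalue rigidity of random regular graphs. arXiv:2405.12161. See also Theorem 1.1 of their \emph{Ramanujan property and edge universality of random regular graphs}, arXiv:2412.20263.
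\bibitem{HY} J. Huang and H.-T. Yau. Spectrum of random $d$-regular graphs up to the edge. \emph{Comm. Pure Appl. Math.} 77, 2024.
\bibitem{Lo} L. Lov\'asz. On the Shannon capacity of a graph. \emph{IEEE Trans. Inform. Theory} 25, 1979.
\bibitem{Lu} T. \L uczak. A note on the sharp concentration of the chromatic number of random graphs. \emph{Combinatorica} 11, 1991.
\bibitem{MRX} S. Mohanty, P. Raghavendra, and J. Xu. Lifting sum-of-squares lower bounds: degree-2 to degree-4. In \emph{Proc. STOC}, 2020.
\bibitem{MS} A. Montanari and S. Sen. Semidefinite programs on sparse random graphs and their application to community detection. In \emph{Proc. STOC}, 2016.
\bibitem{PX} A. Potechin and J. Xu. Sharp Lov\'asz-theta bounds on random graphs. arXiv:2609.30064.
\bibitem{Wo} N. C. Wormald. Models of random regular graphs. In \emph{Surveys in Combinatorics}. Cambridge University Press, 1999.
\end{thebibliography}

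\appendix

\section{Proof of Lemma~\ref{lem:flux}}

Write $Y=Y_o$ and $\Xi=PYP$, so that $PY=\Xi T$. Let $x$ be a leaf. The $(o,o)$, $(x,o)$ and $(x,x)$ entries of this identity read
\begin{align*}
zy_o+\textstyle\sum_{x'\sim o}Y_{ox'}&=O(\omega_o)\,,\\
pY_{ox}+y_o&=-(m/p)\,\Xi_{xx}+O(\omega_o)\,,\\
py_x+Y_{ox}&=m\,\Xi_{xx}+O(\omega_o)\,.
\end{align*}
The last two give $(p^2+1)Y_{ox}=-p(y_o+y_x)+O(\omega_o)$. Substituting in the first, we find
\[
(Ay)_o=(p^2+q/p^2)\,y_o+O(\omega_o)\,.
\]
Since $p^2+q/p^2=d+o(1)$, it follows that $\|(dI-A)y\|_s\le C\|\omega\|_s+o(1)\|y\|_s$.

The operator $(A/d)^k-\J/n$ has norm at most $2$ on $\ell^1$ and $\ell^\infty$, and norm at most $e^{-ck}$ on $\ell^2$. By Riesz--Thorin, its norms on $\ell^s$ are summable over $k$. Hence $\|y-\bar y\|_s\le C_s\|(dI-A)y\|_s$, and so
\[
\|y\|_s\le C_s(|\bar y|+\|\omega\|_s)\,.
\]
Finally, the equations above give $\Xi_{xx}=O(|y_o|+|y_x|+\omega_o)$, and $Y=T\Xi T$. \qed

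\section{Proof of Lemmas~\ref{lem:local} and~\ref{lem:third}}\label{app:switch}

We use the notation of Section~\ref{sec:stars}. The resolvent identity $R=R^\pi+R\Delta R^\pi$ gives
\begin{equation}\label{eq:I1}
PR_{S\cdot}=(P^\pi+PE\Delta)R^\pi_{S\cdot}\,.
\end{equation}
Keep only the columns in $S$ and multiply on the right by $P^\pi$. This gives
\begin{equation}\label{eq:I2}
PEP=P^\pi E^\pi P^\pi+PE\Delta E^\pi P^\pi\,.
\end{equation}

To apply Lemma~\ref{lem:flux}, we must bound an entry between two leaves of a random star. We always do this as follows. Let $\pi$ exchange one leaf between two stars. Let $x,y$ be leaves that share a star in $G^\pi$ but lie in different stars of $G$. Since $\pi$ preserves the law, it is enough to bound the $(x,y)$ entry computed in $G^\pi$. We compare it with the $(x,y)$ entry in $G$, where the two stars are independent.

Call the outcome \emph{exceptional} if the stars overlap, or if one of $G,G^\pi$ is not in $\good$. This has probability $o(\delta^4)$. Expressions involving both graphs are evaluated off the exceptional event, and we bound the contribution of that event separately.

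\begin{proof}[Proof of Lemma~\ref{lem:local}]
Fix $z\in\disc$. Put $Y_o=R[o]-T$, $\ell=\|Y_o\|_{L^2}$ and $b=(nt)^{-1/2}\ge\delta^2$. By~\eqref{eq:traces}, the mean diagonal entry is $\bar y=o(b)$. Also by~\eqref{eq:traces}, an entry of $R$ between independent stars has $L^2$ norm at most $Cb$. With (F2), this gives
\[
\E_\good|E|^4\le o(1)\,\ell^2+Cb^2\,.
\]

The center row of $PY_o$ vanishes, because $(A+zI)R=I$. For two leaves, \eqref{eq:I2} gives
\[
|(P^\pi E^\pi P^\pi)_{xy}|\le|(PEP)_{xy}|+C|E|^2+C|E^\pi|^2\,.
\]
The right side has $L^2$ norm at most $Cb+o(1)\ell$. Exceptional outcomes add $o(\delta^2)$, since the entries are bounded. Lemma~\ref{lem:flux} with $s=2$ now gives $\ell\le Cb+o(1)\ell$. So $\ell\le Cb$, and $\|E\|_{L^2}\le Cb$.

This holds uniformly on $\disc$, which has radius $t^2/2$. Cauchy's integral formula gives the cases $k\ge2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:third}]
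Let $z=z_t$ and $F=R^2$. Put $\ell=\|F_{ij}\|_{L^3}$ and $b=\gamma^{-5/2}=(nt^5)^{-1/2}\ge1$. On $\good$ we have $0\prec R\preceq Ct^{-2}I$ and $R_{ii}\le C$. So $|F_{ij}|\le Ct^{-2}$ and $(F^2)_{ii}\le Ct^{-6}$. For every $i$, therefore,
\begin{equation}\label{eq:crude}
\|Re_i\|_3^3\le CF_{ii}/n\,,\qquad\|Fe_i\|_3^3\le Ct^{-8}/n\,.
\end{equation}
By Lemma~\ref{lem:local}, $F_{ii}$ differs from a number of order $1/t$ by at most $Cb$ in $L^2$. Together with $F_{ii}\le Ct^{-2}$, this gives $\E_\good F_{ii}^4\le Cb^2t^{-4}=o(n)$.

Let $j$ be uniform and independent of the stars, and let $u=Fe_j$. By Lemma~\ref{lem:local}, $\|u\|_2^2=(R^4)_{jj}/n$ has $L^2$ norm at most $Cb^2$. Apply Lemma~\ref{lem:flux} with $s=3/2$ to $Y_o=(uu^\top)[o]$, and average over $G$ and $j$. We get
\[
\ell^2\le Cb^2+C\|\omega_o\|_{L^{3/2}}\,.
\]
The entries that define $\omega_o$ are products of two coordinates of $h=Pu_S$. The center coordinate $h_o=R_{oj}$ has $L^3$ norm $o(1)$, so the products involving it contribute $o(1)\ell$.

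For two leaves, differentiate~\eqref{eq:I1} in $z$. We have $R'=-F$ and $|P'|+|T'|\le C/t$, so
\[
|h-h^\pi|\le Cw\,(|R_{Sj}|+|R^\pi_{Sj}|)+C|E|\,|F^\pi_{Sj}|\,,\qquad
w=t^{-1}+\sum_{i\in S}(F_{ii}+F^\pi_{ii})\,.
\]
Average first over $j$, using~\eqref{eq:crude}. The third moment of the first term is at most $C\,\E w^4/n=o(1)$. That of the second is at most $C(nt)^{-1}t^{-8}/n=o(1)$. Exceptional outcomes do not depend on $j$, so they add $o(\delta^4)\,t^{-8}/n=o(1)$ to the $3/2$ moment of $h^\pi_xh^\pi_y$. Hence
\[
\|h^\pi_xh^\pi_y\|_{L^{3/2}}\le\|h_xh_y\|_{L^{3/2}}+o(1)(1+\ell)\,.
\]
Given $G$ and $j$, the variables $h_x$ and $h_y$ are independent, and their second moments are at most $C\|u\|_2^2$. So $\|h_xh_y\|_{L^{3/2}}\le Cb^2$. Altogether $\ell^2\le Cb^2+o(1)(1+\ell)$, which gives $\ell\le Cb$.
\end{proof}

\section{Proof of Lemma~\ref{lem:opt}}

We work on $\good$. Here $R$, $P$ and $E$ are evaluated at $z_\delta=\lambda+\delta^2$ unless another argument is shown. Let $B=D-z_\delta I$, a diagonal matrix with bounded entries. Then
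\[
H=R-N+Z\,,\qquad\text{where}\quad N=RBR\,,\quad Z=RBHBR\succeq0\,.
\]
By Lemma~\ref{lem:local} with $\gamma=1$, we can write $(R^2)_{ii}=m_2+\xi_i$, with $0<m_2\le C/\delta$ and $\E_\good|\xi|^2\le Cn$. Take $\gamma$ small enough that $\beta m_2\le1/2$.

\emph{Traces.} Weak duality and~\eqref{eq:hyp} give $\tr D\ge\SDP(G)\ge(\lambda-t^2)n$, so $\tr B\ge-2\delta^2n$. By~\eqref{eq:convex},
\[
c|B|^2\le\Psi_G(z_\delta I)-\Psi_G(D)\le-\tr B+\beta\tr N\le-(1-\beta m_2)\tr B+\beta|B||\xi|\,.
\]
Hence $|B|^2$ and $|\tr B|$ are both at most $C\delta^2(n+|\xi|^2)$. This proves the first claim of the lemma. Since $|\tr N|\le m_2|\tr B|+|B||\xi|$, it also gives
\[
\E_\good|\tr N|\le C\delta n\,.
\]

Next, $\Psi_G(D)\le\Psi_G(z_tI)$ implies $\tr H\le\tr R(z_t)+2t^2n/\beta=\tr R(z_t)+2\delta n$. By~\eqref{eq:traces}, $\tr R(z_t)\le\tr R+C\delta n$. Since $\tr Z=\tr H-\tr R+\tr N$, we obtain
\[
\E_\good\tr Z\le C\delta n\,.
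\]
Expanding the square, and using $X_{ii}=1$ and $Z\succeq0$,
\[
|(A+z_tI)^{1/2}W|^2=z_tn-\tr D+\beta\big(\tr R(z_t)-\tr H\big)\le2t^2n+\beta(C\delta n+\tr N)\,.
\]
As $\beta\delta=t^2$, this proves the third claim.

\emph{The block on $S$.} We have $\|E\|_{L^2}\le C\delta^2$ and $P^{-1}=P(\lambda)^{-1}+O(\delta)$. Since $Z\succeq0$, we also have $|Z_{SS}|\le\sum_{i\in S}Z_{ii}$, whose mean is at most $C\delta$. It remains to prove that $\|N_{SS}\|_{L^1}\le C\delta$.

For entries between different stars, note that
\[
|N|^2\le\|R\|_\op^2\,|BR|^2\le C\delta^{-4}\big(m_2|B|^2+|B||\xi|\big)\,.
\]
The mean of the right side is at most $C\delta^{-3}n=C\delta^2n^2$. So these entries have $L^2$ norm at most $C\delta$.

For entries within a star, apply Lemma~\ref{lem:flux} to $Y_o=N[o]$ with $s=4/3$, and take expectations. We have already bounded $\bar y=\tr N/n$. So it is enough to show that $\|\omega_o\|_{L^{4/3}}\le C\delta$. The center row of $PN[o]$ is $O(|B_{oo}|)$, because $(A+z_\delta I)N=BR$. This has $L^2$ norm at most $C\delta$.

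For two leaves, take $\pi,x,y$ as in Appendix~\ref{app:switch}, and put $f=PR_{S\cdot}$. By~\eqref{eq:I1},
\[
P^\pi N^\pi_{SS}P^\pi=fB^\pi f^\top+O(|E|\,|N^\pi_{SS}|)\,,\qquad
|N^\pi_{SS}|\le C\Big(m_2+\sum_{i\in S}|\xi^\pi_i|\Big)\,.
\]
Since $E$ is bounded and $\|E\|_{L^2}\le C\delta^2$, we have $\|E\|_{L^4}\le C\delta$. By H\"older's inequality, the error term has $L^{4/3}$ norm at most
\[
Cm_2\|E\|_{L^2}+C\|E\|_{L^4}\|\xi_o\|_{L^2}\le C\delta\,.
\]
The same estimate covers the exceptional outcomes, with their indicator in place of $|E|$.

Finally, $|B^\pi-B|\le C$ by~\eqref{eq:stable}, so
\[
|(fB^\pi f^\top)_{xy}|\le|(PN_{SS}P)_{xy}|+C\Big(\sum_jf_{xj}^2f_{yj}^2\Big)^{1/2}\,.
\]
The first term involves only entries between different stars, so it has $L^2$ norm at most $C\delta$. The stars of $x$ and $y$ are independent given $G$. Hence the sum in the second term has mean at most
\[
Cn^{-2}\,\E_\good\sum_j(R^2)_{jj}^2\le C\delta^{-2}/n=C\delta^3\,.
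\]
Thus $\|\omega_o\|_{L^{4/3}}\le C\delta$, which proves the second claim. \qed

\end{document}
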